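# Simplifying plane curves without the second Reidemeister move is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Östlund conjectured that every generic closed plane curve can be turned into a circle by the first and third Reidemeister moves. Hagge and Yazinski found a counterexample, which left the problem of determining the curves for which these two moves suffice. We prove that no algorithm solves this problem. We also prove that no algorithm decides whether a given diagram of the unknot can be untangled without the second Reidemeister move.

## 1. Introduction

A *curve* is a generic immersion of a circle in the plane or the sphere, up to isotopy. Two curves are *(1,3)-homotopic* if they are related by the flat Reidemeister moves R1 and R3, used in either direction. A curve is *simplifiable* if it is (1,3)-homotopic to an embedded circle.

**Previous results.** Östlund [Ö] proved that all finite-degree invariants of (1,3)-homotopy are trivial, and conjectured that every plane curve is simplifiable. Hagge and Yazinski [HY] gave a counterexample with 16 crossings. Ito and Takimura gave one with 15 crossings [IT2]. They also proved that the *RII number*, the number of crossing-decreasing R2 moves needed to reach the circle, is unbounded, and that pretzel and two-bridge projections are simplifiable [IT3].

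The problem of determining all simplifiable curves motivated [IT1]. It has been solved when only the "weak" or only the "strong" form of R3 is allowed [IT1, ITT]. Ito [I] noted the lack of an easily computed invariant detecting the counterexamples, and found one for two-component diagrams. To my knowledge, neither an algorithm nor a hardness result was known for the problem itself.

With all three moves, a plane curve with $n$ crossings can be simplified in $O(n^{3/2})$ moves [CE], and an unknot diagram in polynomially many [L]. Minimizing the number of moves for unknot diagrams is NP-hard [MRST].

**New results.** We show that R1 and R3 can simulate any computation.

**Theorem 1.** *There is an algorithm that takes a two-counter program $\Pi$ and produces a plane curve $D$ with a base point, such that:*

*(a) if $\Pi$ halts, then $D$ is simplifiable in the plane, by moves that avoid the base point;*

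*(b) if $\Pi$ does not halt, then $D$ is not simplifiable, even on the sphere.*

**Corollary 2.** *The following hold both in the plane and on the sphere.*

1. *Simplifiability is undecidable, and in fact $\Sigma^0_1$-complete. Hence (1,3)-homotopy is undecidable and the RII number is not computable.*
2. *It is undecidable whether a given diagram of the unknot can be untangled without R2, even for descending diagrams.*
3. *No computable function of the number of crossings of a simplifiable curve bounds the number of moves, or of intermediate crossings, needed to simplify it.*
4. *For every uniformly computable sequence of integer invariants of (1,3)-homotopy, there is a non-simplifiable curve on which all of them agree with the circle.*

*Proof.* Simplifiable curves can be enumerated, and halting of two-counter programs is $\Sigma^0_1$-complete [M]. This gives 1. A bound as in 3 would permit exhaustive search. A sequence violating 4 would enumerate the non-simplifiable curves.

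For 2, make $D$ a diagram that descends from its base point. Flat moves avoiding the base point lift to Reidemeister moves between descending diagrams. Conversely, an untangling without R2 projects to a simplification of $D$. ∎

**Outline.** The main device is a *filter*: three strands that block the crossings of one chosen pair of transverse strands and let all other crossings through (§4). With filters we build a tangle that runs $\Pi$ and releases a three-strand half twist, the *key*, exactly when $\Pi$ halts (§5). We enclose this tangle in a wall and put many full twists outside. If the key appears, it removes the wall, and the full twists undo the entire curve (§3, §6). Otherwise the wall persists (§7).

Two ideas come from [HY]: tripling a crossing, and pushing a crossing across the boundary of a box.

## 2. Local moves

A *tangle* is a generic immersion of finitely many arcs, its *strands*, in a disk, with ends on the boundary. A *long curve* is a tangle with one strand. From now on a *move* is R1 or R3, and $\sim$ denotes equivalence under moves. A long curve is simplifiable if it is equivalent to an embedded arc.

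Crossings keep their identity under R3, which exchanges two consecutive crossings on each of three branches. Therefore:

> **(∗)** Moves never create or destroy a crossing of two different strands. If a move exchanges a $u$–$s$ crossing and a $u$–$t$ crossing along $u$, the third vertex of its triangle is an $s$–$t$ crossing. In particular, this cannot happen if $s$ and $t$ are disjoint.

A *braid* is a flat braid diagram, that is, a word in the crossings $\sigma_i$, read downward. It is *pure* if its permutation is trivial, and *reduced* if no two strands cross twice. Braid relations are isotopies or R3 moves.

Reduced braids with the same permutation are related by braid relations. Every braid can be made reduced by braid relations and deletions of squares $\sigma_i^2$ [BB, Theorem 3.3.1]. Let $\Delta=\Delta_n$ be the reduced braid in which all pairs of the $n$ strands cross. It can be written to begin, or to end, with any $\sigma_i$. Also $\Delta\sigma_i\sim\sigma_{n-i}\Delta$, so $\Delta^2$ commutes with every braid.

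For $i=1,2$, let $U_i$ be the crossingless tangle with one upper end and three lower ends in which a maximum joins positions $i$ and $i+1$. Let $V_i$ be its upside-down version. Then

$$U_1\sigma_2=U_2\sigma_1,\qquad \sigma_2V_1=\sigma_1V_2,\qquad U_i\sigma_i\sim U_i,\qquad \sigma_iV_i\sim V_i .$$

A strand *zigzags* across a band of parallel strands if it crosses the band three times, in alternating directions, without crossing itself. Write $H$ for three parallel passes through the band. The two forms of a zigzag are $U_2HV_1$ and $U_1HV_2$.

**Lemma 3.** *(a) $U_2HV_1\sim U_1HV_2\sim U_1H\Delta_3V_1$.*

*(b) Suppose one strand zigzags across a band and an adjacent strand crosses the band straight. A crossing of these two strands can be moved from one side of the band to the other.*

*Proof.* (a) The $\sigma_i$ commute with $H$ by R3. Hence

$$U_2HV_1\sim U_2\sigma_1HV_1=U_1\sigma_2HV_1\sim U_1H\sigma_2V_1=U_1H\sigma_1V_2\sim U_1HV_2 .$$

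Adding a kink at each end of $U_1H\sigma_2V_1$ gives $U_1H\sigma_1\sigma_2\sigma_1V_1$.

(b) By symmetry, suppose the straight strand crosses the other from left to right just above the band. Use the form $U_1HV_2$, whose passes are traversed from right to left. Sweep the straight strand leftward across the passes. The crossing travels down the first pass, up the second and down the third, with an R3 move at each strand of the band. ∎

To *triple* a crossing is to replace it by a twist of three crossings. Part (a) of the next lemma is the double bigon theorem of [HY].

**Lemma 4.** *(a) Tripling a crossing of a simplifiable long curve gives a simplifiable long curve.*

*(b) $\Delta_3\sigma_1^2\sigma_2^2\sim\Delta_3\sigma_2^2\sigma_1^2$.*

*(c) Suppose a long curve $X$ contains an $n$-strand braid having $\Delta_n$ and a pure braid $\gamma$ as disjoint factors. If deleting $\gamma$ gives a simplifiable long curve, then $X$ is simplifiable.*

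*Proof.* The two ways of tripling the crossing $\sigma_2V_1=\sigma_1V_2$ are equivalent:

$$\sigma_2^3V_1\sim\sigma_2^2\sigma_1\sigma_2V_2\sim\sigma_1\sigma_2\sigma_1^2V_2=\sigma_1\sigma_2\sigma_1\sigma_2V_1\sim\sigma_1^2\sigma_2\sigma_1V_1\sim\sigma_1^3V_2 .$$

So before any move involving a tripled crossing, we may turn the twist to point into the relevant triangle or monogon. Three moves of the same type then imitate the move. This proves (a).

The same argument gives $\sigma_1\sigma_2^3\sigma_1\sim\sigma_2\sigma_1^3\sigma_2$. Part (b) follows:

$$\Delta_3\sigma_2^2\sigma_1^2\sim\sigma_2(\sigma_1\sigma_2^3\sigma_1)\sigma_1\sim\sigma_2^2\sigma_1^2\Delta_3\sim\Delta_3\sigma_1^2\sigma_2^2 .$$

For (c) it suffices to treat $\gamma=\sigma_i^2$. Slide $\Delta_n$ next to $\gamma$ and write it with $\sigma_i$ at that end. Inserting $\gamma$ now triples a crossing, so (a) applies. ∎

## 3. Curves containing many full twists

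A *∪-tangle* is a tangle built from crossings $\sigma_i$ and local minima, with no local maxima. A *∩-tangle* is the upside-down notion. The *pairing* of a tangle records which ends are joined.

Let $X$ be a long curve with a marked *box* through which $n$ parallel strands pass. Let $X(N)$ be the result of inserting $\Delta_n^{2N}$ in the box. Call $X$ *good* if $X(N)$ is simplifiable for some $N\ge1$.

**Lemma 5.** *The following operations do not affect goodness:*

1. *making moves outside the box, or sliding the box through an $n$-strand braid or across a strand that crosses all $n$ strands in succession;*
2. *inserting or deleting a square in an $n$-strand braid attached to the box;*
3. *replacing a ∪-tangle whose upper ends are the $n$ lower ends of the box by another ∪-tangle with the same pairing, and likewise for ∩-tangles above the box.*

*Proof.* Part 1 is immediate.

For part 2, insertion preserves goodness by Lemma 4(c). For deletion, slide the box next to the square. Write $\Delta\sim\sigma_i\rho$. Then $\Delta^2\sim\sigma_i\rho\Delta\sim\sigma_i\Delta\rho'\sim\sigma_i^2\gamma$ for some braid $\rho'$ and some pure braid $\gamma$. By Lemma 4(c), we may therefore delete the square at the cost of increasing $N$ by one.

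Consequently, a braid attached to the box can be replaced by any braid with the same permutation.

For part 3, consider the highest minimum. Replacing $V_1$ by $\sigma_2^2V_1=\sigma_2\sigma_1V_2$ moves it one place to the right, and part 2 allows this. Move it to the right edge and stretch it down below everything else. The part above the next minimum is again an $n$-strand braid. Repeating, we reach $\beta C$, where $\beta$ is a braid and $C$ consists of straight strands on the left and adjacent, unnested minima on the right.

The pairing determines the permutation of $\beta$ up to exchanging the ends of a minimum and permuting the minima. The first change is an R1 move. Exchanging two adjacent minima appends $\sigma_2\sigma_1\sigma_3\sigma_2$, in local indices. Since $\sigma_2\sigma_1\sigma_3\sigma_2C$ is isotopic to $\sigma_2\sigma_1^2\sigma_2C$, part 2 allows this too. ∎

**Proposition 6.** *Let $X$ be a long curve consisting of a ∩-tangle with two upper ends, then the box, then a ∪-tangle with no lower ends. Then $X$ is good.*

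*Proof.* Walking along $X$ enumerates the $n$ positions in the box, and this enumeration determines both pairings. We can change the enumeration arbitrarily by inserting a braid followed by its reverse and sliding the box between them. By Lemma 5, it is thus enough to find one good example for each even $n$.

For $n=2$, take two straight strands and one minimum, and use R1.

Suppose $U\Delta_m^{2N}B$ is a simplifiable example of width $m$. Write its first half twist as $\tau\Delta_{m-1}$, where $\tau=\sigma_1\cdots\sigma_{m-1}$ carries one strand across the band formed by the others. Replace $\tau$ by the zigzag $\tau\tau^{\rm rev}\tau$. The curve stays simplifiable by Lemma 4(c), applied with the second half twist.

By Lemma 3(a), replace the zigzag by $U_1H\Delta_3V_1$. Draw $U_1$ to the upper left of the band and $V_1$ to the lower right. The crossings of $H$, $\Delta_3$ and $\Delta_{m-1}$ together form $\Delta_{m+2}$. We obtain a simplifiable curve $U'\Delta_{m+2}B'$, where $U'$ is a ∩-tangle and $B'$ is a ∪-tangle. By Lemma 4(c), $U'\Delta_{m+2}^2(\Delta_{m+2}B')$ is simplifiable. This is an example of width $m+2$. ∎

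## 4. Filters and looms

A *gap* of a tangle is a boundary arc between consecutive ends. To *add a twist* at a gap is to attach a crossing of those two ends. Suppose some gaps are declared *free*. An *extended move* is a move, or the addition or removal of a twist at a free gap. A *descendant* of a tangle is any tangle obtained from it by extended moves.

We work in a rectangle, with *verticals* running from top to bottom and *horizontals* from left to right. Let $u,v$ be verticals with $u$ to the left of $v$. A *$(u,v)$-filter* consists of three horizontals $w,x,y$, arranged as follows.

```
     u                          v
     |   +---+   |              |   +---+
w ---|---|---|---|--------------|---|---|---
     |   |   |   |              |   |   |
x ---|---|---|---|---\ /--\ /---|---|---|---
     +---+   |   |    X    X    +---+   |
y -----------|---|---/ \--/ \-----------|---
             |   |                      |
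```

The verticals $u$ and $v$ zigzag across $w,x$, so each meets the horizontals in the order $w\,x\,x\,w\,w\,x\,y$. All other verticals cross straight. Somewhere between $u$ and $v$, the strands $x,y$ cross twice, forming a *clasp*. The strand $w$ is disjoint from $x$ and $y$. The first two $x$-crossings of a zigzag form its *tip*.

A *loom* is a stack of braids on the verticals, filters, and single straight horizontals called *levels*. Each filter and each level has its own horizontals. Free gaps are allowed only between ends of verticals, on the top or bottom side.

By (∗), in every descendant each vertical meets the levels and the different filters in their original order. Moreover, each tip remains enclosed between two $w$-crossings, with no other $x$- or $y$-crossing between them. Say that a $u$–$v$ crossing is *above* a $(u,v)$-filter if it precedes the tip on both $u$ and $v$.

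**Lemma 7.** *(a) A crossing of any pair of verticals other than $\{u,v\}$ can be moved through a $(u,v)$-filter.*

*(b) In a descendant of a loom, no extended move changes whether a given $u$–$v$ crossing is above a given $(u,v)$-filter.*

*Proof.* (a) At most one of the two verticals zigzags. If the clasp lies between them, one of them is a straight vertical between $u$ and $v$; slide the clasp across it. Now pass $w,x$ by Lemma 3(b) or by R3, and pass $y$ by R3.

(b) A tip crossing is never consecutive with a $y$-crossing on its vertical. By (∗), it can never be exchanged along $x$ with a clasp crossing. So the clasp always separates the two tips along $x$.

For a $u$–$v$ crossing to stop being above the filter, an R3 move must carry it past the first $x$-crossing on both $u$ and $v$. These belong to the two tips, so they are not consecutive on $x$, and the move is impossible. The reverse move is then impossible too. ∎

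Every vertical crosses every level once. Write $u<_jv$ if, travelling along level $j$, we meet $u$ before $v$. This is a total order, even when the level has self-crossings.

The order of $u,v$ changes exactly when a $u$–$v$ crossing passes the level, which it does on both strands at once. Thus a crossing of distinct verticals has a well-defined position among the levels. Two levels order $u,v$ differently exactly when an odd number of $u$–$v$ crossings lie between them.

**Lemma 8.** *In a descendant of a loom, suppose a vertical $f$ crosses each of $u,v$ exactly once, and $u<f<v$ at two levels. Then no $u$–$v$ crossing lies between those levels.*

*Proof.* Neither crossing with $f$ lies between the levels. If a $u$–$v$ crossing did, follow $u$ from the upper level to that crossing, follow $v$ back, and return along the level. The strand $f$ would cross this closed curve exactly once. This is impossible, since both ends of $f$ are on the boundary of the disk. ∎

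### Imposing rules

Let $\mathcal R$ be a set of ordered pairs of verticals, called *rules*, and suppose the verticals are in an order satisfying them. A *gate* for $\mathcal R$ is a stack consisting of a filter for each rule, then a level, then another filter for each rule.

*In every descendant, the order at that level satisfies $\mathcal R$.* Indeed, for $(u,v)\in\mathcal R$, a $u$–$v$ crossing passing the level would be above the lower $(u,v)$-filter but not above the upper one. No original crossing or added twist has this property, and by Lemma 7(b) none acquires it.

Now partition the verticals into a list of *blocks*, and fix finitely many rule sets $\mathcal R_j$, one for each level. A *configuration* assigns to each block a braid on its strands, cut into consecutive subwords with one cut for each level. Each cut determines an order of the block. The configuration is *admissible* if, at every level $j$, the union of $\mathcal R_j$ and these block orders is acyclic.

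An admissible configuration defines a loom. Place the block braids side by side. At cut $j$, choose a total order $\pi$ extending $\mathcal R_j$ and the block orders, and insert:

1. a reduced braid leading to the order $\pi$;
2. the gate for $\mathcal R_j$;
3. a reduced braid leading to the reversed list of blocks, with the order inside each block unchanged;
4. a reduced braid restoring the list.

At the very bottom, add a *final filter* for each pair of verticals in different blocks.

**Lemma 9.** *Up to moves, this loom is independent of the choices. The following steps between admissible configurations can be realized by moves: moving one letter across a cut, and replacing a subword by an equivalent braid. Adding a twist to a block braid at a free gap can be realized by extended moves.*

*Proof.* Suppose a crossing of $u,v$ is to pass cut $j$. Consider that crossing together with parts 1–3 above. In this region, each pair from different blocks crosses once, $u$ and $v$ cross once, and no other pair of verticals crosses.

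Take $\mathcal R_j$ together with the block orders, omitting the comparison of $u$ with $v$. For each linear extension $\pi$ of this relation, let $T(\pi)$ be the gate in order $\pi$, joined by reduced braids to the top and bottom of the region. Every $T(\pi)$ has exactly the crossing pairs just listed. The regions before and after the step both have this form, up to braid relations.

Any two linear extensions of a partial order are connected through linear extensions by adjacent transpositions. Suppose $\pi,\pi'$ differ by one. The transposed pair is not a rule, and it crosses exactly once in $T(\pi)$. It is adjacent in $\pi$, so the reduced braid containing its crossing can be rewritten with that crossing next to the gate. Lemma 7(a) moves the crossing through the gate, giving $T(\pi')$. This realizes the step.

The same argument without the extra crossing proves independence of the choices. Replacing a subword is immediate. A twist added at the bottom of a block passes the final filters by Lemma 7(a). ∎

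## 5. A loom that runs a program

A *two-counter program* has finitely many lines. One is the halting line and carries no instruction. Each other line has one of two forms:

- increment a specified counter and go to line $j$;
- if a specified counter is zero, go to $j$; otherwise decrement it and go to $j'$.

The program starts at a non-halting line with both counters zero. Fix such a program $\Pi$.

The last three levels of our loom are numbered $1,2,3$. All other levels lie above them. The list of blocks is: the first counter, the *key*, the *idle* block, the second counter, and then the switches defined below.

### Data blocks

Each counter block has four strands, with top order $(c,b,a,f)$. Its initial braid consists of $\Delta_3$ just above level 1 and $F=\sigma_3\sigma_2\sigma_1$ below level 3. Its order is therefore $(a,b,c,f)$ at levels 1–3 and $(f,a,b,c)$ at the bottom. Impose the rules

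$$a<_1c,\qquad a<_3b. \tag{1}$$

The top gap between $b,a$ and the bottom gap between $b,c$ are free. We call them *source gaps*.

The key block has three strands, with $\Delta_3$ just above level 1. The idle block has three strands and no crossings. The bottom gap between these two blocks is also free. We call it the *middle gap*. There are five free gaps in all.

### The control graph

A *demand* is an inequality $u<_jv$ inside a data block. We use five *modes* for a counter, each a set of demands.

| mode | level 1 | level 2 | level 3 |
|---|---|---|---|
| rest | $a<b$ | | |
| open | $b<c$ | | |
| test A | $a<b<f<c$ | $b<a<f<c$ | |
| test C | $a<f<b<c$ | $a<f<c<b$ | |
| zero | $a<f<b<c$ | | $a<f<b<c$ |

Form a graph $\Gamma$ with a vertex for each program line and the following paths, whose interior vertices are all distinct.

- For an increment at line $i$, add the path $i$, test C, open, test A, $j$.
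- For a conditional at line $i$, add the paths $i$, zero, $j$ and $i$, test A, open, test C, $j'$.

An interior vertex demands the named mode of the counter concerned, and rest mode of the other. A line vertex demands rest mode of both. Every vertex except the halting line also demands that the key have its initial order at level 1.

### Switches

A *switch* is a block of two strands $p,q$ crossing once, with $q$ on the left at the top. It is *on* at a level if $p<q$ there, that is, if its crossing is above that level. A switch that is on at one level is on at all lower levels.

To *wedge* a switch between $u$ and $v$ at a level is to impose the rules $u<p$ and $q<v$ there. If the switch is on at that level, this forces $u<v$.

Take one switch for each vertex of $\Gamma$ and one for each demand. Impose the following rules.

1. At the top level, $p_{s_i}<q_{s_{i+1}}$, where $s_1,s_2,\ldots$ is a cyclic enumeration of the vertices.
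2. For each pair of distinct nonadjacent vertices $s,t$, use a new level at which $s$ is wedged between $q_t$ and $p_t$.
3. For each vertex $s$ and each demand $d$ of $s$, use a new level at which $s$ is wedged between $p_d$ and $q_d$.
4. For each demand $d=(u<_jv)$, wedge $d$ between $u$ and $v$ at level $j$.

Call a vertex *active* if its switch is on at the top level. If no vertex were active, the first rules would give a directed cycle. Hence in every descendant of a loom with these rules:

> **(†)** Some vertex is active, distinct active vertices are adjacent, and all demands of an active vertex hold.

Conversely, suppose a configuration satisfies (1), has an active vertex, and satisfies $u<v$ wherever a switch wedged between $u$ and $v$ is on. Then it is admissible. At the top level, the cycle is not coherently oriented. At any other level, put the blocks not wedged there side by side. For each wedged switch that is on, insert $p,q$ immediately after $u$. For each that is off, put $q$ at the far left and $p$ at the far right.

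Say a configuration is *in state $s$* if three conditions hold: the crossings of the switches for $s$ and its demands are above all levels; all other switch crossings are below all levels; and the data blocks satisfy (1) and the demands of $s$. Such a configuration is admissible.

If $t$ is adjacent to $s$ and the demands of $t$ also hold, we can pass to state $t$. Raise the switches for the demands of $t$, raise $t$, lower $s$, and lower the demand switches no longer needed. Every intermediate configuration is admissible by the criterion above.

Let $M$ be the loom of the configuration whose state is the starting line and whose data braids are the initial ones.

**Proposition 10.** *(a) If $\Pi$ halts, then moves and added twists at source gaps turn $M$ into a tangle ending with $\Delta_3$ on the three bottom ends of the key.*

*(b) If $\Pi$ does not halt, then in every descendant of $M$ the three crossings between distinct key strands lie above level 1.*

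*Proof of (a).* We use the steps of Lemma 9. Put $e_A=\sigma_1^2$ and $e_C=\sigma_2^2$. Represent the counter value $\nu$ by

$$\Delta_3S\ \mid\ \varnothing\ \mid\ (e_Ae_C)^\nu\ \mid\ F .$$

The bars are levels 1, 2, 3, and the *supply* $S$ is a word in $e_A,e_C$. Call the third subword the *stack*. By Lemma 4(b), the supply can be reordered at will. Note also that $\sigma_iF\sim F\sigma_{i+1}$ for $i=1,2$.

In the starting state the stack is empty. Two twists at the top source pass $\Delta_3$ and become $e_A$. Two twists at the bottom source pass $F$, become $e_C$, and move up through the three levels. We may therefore begin with a supply large enough for the entire halting computation.

Rest mode allows $e_C$ to move between the supply and the top of the stack. Open mode allows the same for $e_A$.

To meet the demands of a test, first move $F$ above level 3. Then proceed as follows.

- If the stack begins with $e_A$, the third subword can be rewritten to begin with $\sigma_3\sigma_1$. Move $\sigma_3$ above level 1 and $\sigma_1$ above level 2. This satisfies test A.
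- If it begins with $e_C$, the third subword can be rewritten to begin with $\sigma_3\sigma_2\sigma_3$. Move $\sigma_3\sigma_2$ above level 1 and the next $\sigma_3$ above level 2. This satisfies test C.
- If it is empty, move $\sigma_3\sigma_2$ above level 1. This satisfies zero mode.

These steps keep $a<b<c$ at levels 1 and 3. They can thus be performed or undone in either rest or open mode.

To increment, push $e_C$, pass through test C, push $e_A$ in open mode, and pass through test A. To decrement, do the reverse. To take a zero branch, pass through zero mode.

In this way we reach the halting state. It makes no demand on the key, so the key's $\Delta_3$ can move below level 3 and through the final filters.

*Proof of (b).* Consider any sequence of extended moves. Each changes the activity of at most one vertex. By (†), we can choose for each extended move a *current vertex* that is active both before and after it. Successive current vertices are active at a common moment, so they are equal or adjacent. They form a walk in $\Gamma$ from the starting line.

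For one counter, list the crossings of $b$ with $a$ and $c$ below level 1, in their order along $b$. Write $A$ for a crossing with $a$ and $C$ for a crossing with $c$. Call the resulting word $K$. It is initially empty.

By (1), the unique $a$–$c$ crossing stays above level 1. By (∗), no move can exchange an $A$ and a $C$ in $K$. So $K$ changes only in two ways:

- a letter is added or deleted at the start, when a crossing passes level 1;
- a $C$ is added or deleted at the end, at the bottom source.

Let $\nu$ be the number of maximal runs of $A$'s in $K$, and let $\mu$ be the number in the word $AK$. In rest mode no $A$ passes level 1, so $\nu$ is constant. In open mode no $C$ passes level 1, so $\mu$ is constant. In the other three modes both are constant.

In test A, an $A$ lies between levels 1 and 2, and by Lemma 8 no $C$ does. Thus $K$ begins with $A$, and $\mu=\nu$. In test C, likewise, $K$ begins with $C$, and $\mu=\nu+1$. In zero mode, Lemma 8 excludes an $A$ between levels 1 and 3, and (1) has prevented any from passing below level 3. Thus $\nu=0$.

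Now consider the walk between two successive visits to line vertices. On an increment or decrement path, $\mu$ is constant. It equals $\nu$ at the test A end and $\nu+1$ at the test C end. On a zero path, $\nu=0$ throughout. The other counter's value of $\nu$ is unchanged.

Therefore the triple (line, $\nu_1,\nu_2$) either stays the same or changes by one step of $\Pi$, forward or backward. Since $\Pi$ is deterministic, both kinds of step preserve whether the computation from that triple halts; this observation goes back to Post [P]. So the walk never reaches the halting line. The key's order at level 1 therefore never changes, and no crossing of two key strands passes that level. ∎

## 6. The curve, and the halting case

Draw all zigzags of $M$ as in the filter picture. Then $M$ is a braid when read diagonally, from its left and top sides to its bottom and right sides. To see this, take the layers from top to bottom and read each filter or level from left to right.

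Keep the six bottom ends of the key and idle blocks pointing down. Bend all other ends upward without adding crossings, taking the remaining bottom ends around the left or right side according to which side of the six they lie on. This exhibits $M$ as a ∪-tangle with six lower ends.

Group its upper ends into *real bundles*. The two ends at a source gap form one bundle, and every other end forms a bundle by itself. Before, after and between the real bundles, insert *dummy bundles*. Each consists of two strands joined below by a minimum. Let $n$ be the total number of strands in all bundles.

Above all this, place a *wall* of three new horizontals $w,x,y$. Each bundle zigzags across $w,x$ and crosses $y$, as in the filter picture, with its strands running parallel. Put an $x$–$y$ clasp between every two consecutive bundles. Join the left ends of the wall to the key and the right ends to the idle block, by disjoint arcs around the sides of $M$.

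Above the wall put $\Delta_n^{2N}$, and above that a ∩-tangle $U$ with two upper ends. In $U$, join the two strands of each source bundle directly by a maximum. This creates no closed component, since it only joins $a$ to $b$ and $b$ to $c$ in each counter. Pair the remaining ends so that the whole diagram is one long curve $D(N)$.

In the following sketch, double lines stand for three parallel strands.

```
               |     |
        [         U         ]
        [    full twists    ]
   ╔════[       wall        ]════╗
   ║      ∪ | ∪ | ∪ | ∪ | ∪      ║
   ║    [         M         ]    ║
   ║       key ║     ║ idle      ║
   ╚═══════════╝     ╚═══════════╝
```

Let $E(N)$ be the same long curve with a *plain wall*: three straight lines, with no zigzags or clasps.

**Lemma 11.** *For every program $\Pi$, the curve $E(N)$ is simplifiable for some $N\geq1$.*

*Proof.* We use Lemma 5. Slide the box below the plain wall. Replace the ∪-tangle beneath it by a braid followed by a crossingless tangle with three straight strands on each side and minima in the middle. Slide the box and this braid back above the wall.

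The three leftmost strands now run down across the wall and turn around to become the wall. They form a curl of three parallel strands. So do the three rightmost strands.

Such a curl is equivalent to a braid. Up to reflection, it is

$$(\sigma_3\sigma_2\sigma_1)(\sigma_4\sigma_3\sigma_2)(\sigma_5\sigma_4\sigma_3)$$

with its last three positions closed by nested arcs. When the highest generator occurs once, R1 deletes it together with the innermost closing arc. Writing only indices, with arrows for R1, we have

$$321432543\to32143243\sim32134323\to3213323\sim2123212\to212212 .$$

Replace both curls by braids. The left three strands now cross the middle strands and join the right three by nested minima. Everything below the box is a ∪-tangle, so Proposition 6 applies. ∎

Find such an $N$ by searching through all $N$ and all move sequences in parallel. The search terminates whether or not $\Pi$ halts. Define $D$ by closing $D(N)$ with an arc at the top, and put the base point on that arc. This is the algorithm of Theorem 1.

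**Proof of Theorem 1(a).** We work with the long curve $D(N)$. Twists can be supplied at any source gap: create them by R1 at the corresponding maximum of $U$, commute them through $\Delta_n^{2N}$, and slide them down the bundle through the wall. By Proposition 10(a), we can release the key $\Delta_3$ and bring it to the left end of the wall.

We now make the wall plain, from left to right. Each change is a sequence of moves or a deletion as in Lemma 4(c). So it suffices that the final curve be simplifiable.

Suppose the key has reached a bundle with $r$ strands, where $r\in\{1,2\}$. Read diagonally, the zigzag is a braid $GG^{\rm rev}G$ on $r+2$ strands. Here $G$ carries the bundle across the two upper wall lines.

Write the key so that it ends with a crossing of those two lines. If $r=2$, also write $\Delta_n^{2N}$ so that it ends with a crossing of the two bundle strands. These one or two crossings, together with the first $G$, form $\Delta_{r+2}$. Delete the pure braid $G^{\rm rev}G$. Slide the key across the straightened bundle, and use it to delete the next clasp.

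When the wall is plain, slide the key back and undo the computation in $M$, including the source twists. The result is $E(N)$, which is simplifiable. ∎

## 7. The non-halting case

Regard $D$ as a curve on the sphere. Let $\Sigma$ be the boundary of the rectangle containing $M$, and let $O$ be the tangle in the complementary disk. Give $O$ the same five free gaps.

The strands of $O$ are the wall strands $w,x,y$ and some others, which we call *black*. The middle gap lies between the two ends of $w$. The six other gaps next to an end of a wall strand are the *wall gaps*. Every remaining gap is a source gap or lies between consecutive real bundles.

All descendants of $M$ and $O$ are connected diagrams. So each boundary face meets exactly one gap and has at least one corner at a crossing. Call its number of such corners the *depth* of that gap. Depth 1 means that the two ends at the gap lead directly to the same crossing.

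**Lemma 12.** *In every descendant of $O$, the wall gaps have depth at least 2, and the gaps between real bundles have depth at least 3.*

*Proof.* The strand $w$ remains disjoint from $x$ and $y$. As in Lemma 7, the tips of the wall persist, and clasps always separate the tips of different bundles along $x$.

Call a black subarc *hot* if it runs between two different tips and has no $x$-crossing in its interior. Initially these are the arcs that go up from one tip, through $U$, and down to another. The complementary black subarcs are *cold*. Each cold arc belongs to one bundle, and so does each crossing of a black strand with $x$ or $y$. This description persists, because such a crossing never passes a $w$-crossing along a black strand.

For each hot arc $h$, choose a crossing with a hot arc $h'$ that has no end bundle in common with $h$. Call it the *guard* of $h$. It exists because any two hot arcs cross in $\Delta_n^{2N}$, there are at least four hot arcs, and at most two others share a bundle with $h$.

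The guard cuts $h$ into two halves. Assign each half to the bundle at its end. Along a black strand, the assigned bundle now changes only at guards.

We claim that the following properties persist. They all hold initially.

1. Each guard remains a crossing of the same two hot arcs.
2. If two black branches cross and at least one is cold, they belong to the same bundle.
3. Along $x$, and along $y$, the black crossings occur in the left-to-right order of their bundles.

They are preserved by R1 and by twists at free gaps. They are also preserved by an R3 move that has at most one black branch or has a branch on $w$. Two cases remain.

*Three black branches.* The only possible failure is that a crossing with a cold branch, in some bundle $i$, passes the guard of a hot arc $h$ along $h$. By property 2, $i$ is an end bundle of $h$. The third vertex of the triangle is a crossing of that cold branch with $h'$. So $i$ is also an end bundle of $h'$, a contradiction.

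*Two black branches and a branch of $x$ or $y$.* Let $X$ be the crossing of the black branches. We claim that the other two vertices belong to the same bundle. If a branch of $X$ is cold, this follows from property 2. If both are hot, the other two vertices are tip crossings consecutive on $x$, and it follows from the clasps. Thus $X$ is not a guard, and after the move both its branches belong to that bundle. All three properties are preserved.

Now consider the wall gaps. The strands $w$ and $x$ are disjoint. From either end, $x$ meets a tip before it meets $y$. From either end, the first black crossing on $y$ belongs to a dummy bundle, by property 3. So no wall gap has depth 1.

Finally, consider a gap between two real bundles. Let $X$ and $Y$ be the first crossings met from its two ends. They are reached along cold arcs of different bundles, so property 2 excludes depth 1. If the depth were 2, an edge would join $X$ to $Y$ along their other branches. We rule out each possibility for this edge.

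- It is not on $w$, because each black end meets $x$ before $w$.
- It is not on $x$ or $y$, by property 3, because a dummy bundle intervenes.
- It is not black, because by property 2 its two ends would belong to different bundles, with no guard between them.

So the depth is at least 3. ∎

**Proof of Theorem 1(b).** Suppose $\Pi$ does not halt. We first check that the wall gaps have depth at least 2 in every descendant of $M$.

Depth 1 would require a crossing that is last on the two verticals ending at the gap. Two key strands have no such crossing, by Proposition 10(b). Two idle strands never cross. In the remaining cases, the verticals lie in different blocks and are not the pair at the middle gap. All their crossings are then original ones, and these stay above their final filter by Lemma 7(b).

We now show by induction that every curve obtained from $D$ by moves is the union, along a circle $\Sigma$, of a descendant of $M$ and a descendant of $O$, with corresponding gaps matched.

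In such a curve, the number of corners of the face meeting a gap is the sum of the two depths there. This sum is always at least 2. By Lemma 12 and the preceding check, it is at least 4 unless the gap is free.

Thus no monogon meets $\Sigma$, and every R1 move can be made on one side of $\Sigma$. The same holds for an R3 move whose triangle misses $\Sigma$.

A triangle that meets $\Sigma$ does so at a free gap, with depths 1 and 2. Push $\Sigma$ across the crossing on the side of depth 1. This removes a twist at a free gap from one tangle and adds it to the other, so both are still descendants. The triangle now lies on one side, and the move can be made there. This completes the induction.

Every descendant of $M$ has crossings. Hence $D$ is not simplifiable. ∎
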